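\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\vt}{\vartheta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reductions for non-exceptional slopes]{Reductions of Galois representations for non-exceptional slopes over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

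\begin{abstract}
We consider crystalline representations of any dimension of the Galois group of any $p$-adic field, with a fixed Hodge filtration. Away from a bounded number of hyperplanes in the space of slopes, we show that the semisimplified mod $p$ reduction is induced from a character whose restriction to inertia is constant on each chamber. In dimension two over unramified fields we compute this character under a Diophantine condition, for slopes which may be arbitrarily large.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be any prime and let $K$ be a finite extension of $\Q_p$. This paper is about how the mod $p$ reduction of a crystalline representation of $G_K$ depends on its slopes. Most of what is known concerns the two dimensional representations $V_{k,a_p}$ of $G_{\Q_p}$. Slopes in $(0,1)$ were treated in \cite{BuG09}, slopes in $(1,2)$ by Bhattacharya and Ghate \cite{BG15} (see \cite{GR} for slope $\frac32$), and many fractional slopes below $p-1$ in \cite{BGV}. For $K\neq\Q_p$ there are results on special families \cite{Dou}, results on the automorphic side for slopes in $(0,1)$ \cite{GP}, and an algorithm for individual representations \cite{CL}.

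The table in \cite[Thm.~1.1]{BG15} has a notable feature. Once the slope $\frac32$ is discarded, every entry, even the reducible one, is induced from a character of $G_{\Q_{p^2}}$ which does not depend on $a_p$. We prove that this feature persists for all primes, base fields, dimensions and weights, and for all slopes outside finitely many hyperplanes. We then compute the character in a large family of cases.

Let $q=p^f$ be the order of the residue field of $K$, let $\pi$ be a uniformizer, and normalize $v$ by $v(\pi)=1$. Let $K^{\mathrm{gal}}\subset\bar\Q_p$ be the Galois closure of $K$. Fix an embedding $\tau$ of the maximal unramified subfield of $K$ in $\bar\Q_p$. Each embedding $\sigma:K\to\bar\Q_p$ extends $\tau\circ\mathrm{Frob}^{i(\sigma)}$ for a unique $0\le i(\sigma)<f$. Let $\omega_{fm}$ be a fundamental character of level $fm$ lying over $\tau$. We write $\ind(\omega_{fm}^n)$ for the \emph{semisimplification} of the induction of $\omega_{fm}^n$ from the unramified extension of $K$ of degree $m$, and $\unr(\lambda)$ for the unramified character with value $\lambda$ on geometric Frobenius.

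Let $V$ be a $d$-dimensional crystalline representation of $G_K$ over $\bar\Q_p$ with non-negative Hodge--Tate weights, the cyclotomic character having weight $1$. Let $D$ be the $\tau$-component of $D_{\mathrm{cris}}(V^*)$. Suppose that $\varphi^f$ acts on $D$ by $\alpha=\diag(\alpha_1,\dots,\alpha_d)$. The \emph{slopes} $v(\alpha_i)$ add up to $\sum_\sigma w_\sigma$, where $w_\sigma$ is the sum of the weights at $\sigma$. Moving the Hodge filtration at $\sigma$ to $D$ by $\varphi^{i(\sigma)}$ gives a family of flags $x=(\mathrm{Fil}_\sigma)$ in $\bar\Q_p^d$. The pair $(\alpha,x)$ determines $V=V_{\alpha,x}$, and the pairs which occur are the weakly admissible ones \cite{CF}. Let $\bar V_{\alpha,x}$ denote the semisimplified reduction.

\begin{theorem}\label{main}
Fix $K$, $d\ge2$ and the Hodge--Tate weights. There is an integer $C$ with the following property. For every family of flags $x$, defined over a finite extension $E_0$ of $K^{\mathrm{gal}}$, there are at most $C$ hyperplanes
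$$n_1v(\alpha_1)+\dots+n_{d-1}v(\alpha_{d-1})=\gamma,\qquad n_i\in\Z,\quad |n_i|\le C,\quad \gamma\in v(E_0^\times),$$
such that, if $(\alpha,x)$ is admissible and its slopes lie on none of them, then
$$\bar V_{\alpha,x}\cong\ind(\omega_{fd}^n)\otimes\unr(\lambda).$$
The integer $n$ can be chosen to depend only on the connected component of the complement of these hyperplanes in $\R^{d-1}$ which contains the slopes.
\end{theorem}

We call the slopes on these hyperplanes \emph{exceptional}. The unramified twist can be recovered from the determinant. The determinant also yields:

\begin{cor}\label{irred}
Let $p$ be odd and $d=2$, with weights $(0,k_\sigma-1)$. Assume that $\sum_\sigma(k_\sigma-1)$ is odd, as happens when all the $k_\sigma$ are even and $[K:\Q_p]$ is odd. For each $x$, the representation $\bar V_{\alpha,x}$ is irreducible for all but at most $C$ values of $v(\alpha_1)$. It is irreducible whenever $v(\alpha_1)$ has order greater than $C$ modulo $v(E_0^\times)$.
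\end{cor}

For $K=\Q_p$ and even $k$, reducibility is conjectured to force an integral slope \cite[Conj.~4.1.1]{BuG16}. Cases of this are proved in \cite{BG15}, \cite{BGV} and \cite{LTXZ}. Over larger fields the exceptional slopes must be allowed to move with the filtration, as an example in Remark~\ref{remarks} shows.

We turn to the value of $n$. Let $K$ be unramified, $\pi=p$ and $d=2$. Let the weights at $\tau\circ\mathrm{Frob}^j$ be $(0,h_j)$, with $h_j\ge1$ and $j\in\Z/f\Z$. If no Hodge line is an eigenline of $\varphi^f$, then the components of $D_{\mathrm{cris}}(V^*)$ have bases $e_j,e_j'$ such that
$$\mathrm{Fil}^{h_j}=\langle e_j+e'_j\rangle,\quad \varphi(e_{j+1})=\lambda_je_j,\quad \varphi(e'_{j+1})=\mu_je'_j,\quad v(\lambda_j\mu_j)=h_j.$$
Put $s_j=v(\lambda_j)$, so that $v(\alpha_1)=\sum_js_j$.

A \emph{pattern} consists of rational numbers $a_j,b_j$ and signs $\epsilon_j$, for $j\in\Z/f\Z$, with $\prod_j\epsilon_j=-1$, subject to two conditions. First, with $a_j'=pa_{j+1}$ and $b'_j=pb_{j+1}$,
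$$a_j\le a'_j,\qquad a'_j+1\le b_j\le b'_j,\qquad (a'_j-a_j)+(b'_j-b_j)=h_j.$$
Second, the following numbers are integers:
$$(m^a_j,m^b_j)=\begin{cases}(a'_j-a_j,\ b'_j-b_j),&\text{if }\epsilon_j=1,\\ (b'_j-a_j,\ a'_j-b_j),&\text{if }\epsilon_j=-1.\end{cases}$$
Put $\vt_j=b_j-a_j$, with fractional part $\{\vt_j\}$. Let $\Pi_j(\nu)$ be the product of all non-zero integers $k$ such that $\nu+k\in[a_j,a'_j]\cup[b_j,b'_j]$. As $\prod_j\epsilon_j=-1$, there are unique rational numbers $\zeta_j$ with
\begin{equation}\label{zeta}
\zeta_{j+1}-\epsilon_j\zeta_j=2s_j-h_j+(p-1)\vt_{j+1}+v\left(\frac{\Pi_j(b'_j)\,\Pi_{j+1}(a_{j+1})}{\Pi_j(a'_j)\,\Pi_{j+1}(b_{j+1})}\right).
\end{equation}

\begin{theorem}\label{explicit}
Take a pattern such that
\begin{equation}\tag{$\dagger$}\label{hyp}
(p-1)\,|\vt_j-k|>4(1+v(k))\quad\text{for all $j$ and all integers }k\ge1.
\end{equation}
Suppose that
\begin{equation}\label{cell}
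-\{\vt_j\}-v(m_j^b)\ \le\ \zeta_j\ \le\ 1-\{\vt_j\}+v(m^a_j)\quad\text{for all }j.
\end{equation}
\begin{enumerate}
\item[(i)] If all $2f$ inequalities are strict, then $\bar V\cong\ind\big(\omega_{2f}^{(q^2-1)a_0}\big)\otimes\unr(\lambda)$, and this is irreducible.
\item[(ii)] If exactly one of them is an equality, then $\bar V$ is reducible.
\end{enumerate}
\end{theorem}

For $K=\Q_p$ the theorem reads as follows. In contrast with \cite{BGV}, the slope need not be less than $p-1$.

\begin{cor}\label{Qp}
Write $h=k-1=n+(p-1)N$ with $n,N\ge1$, and assume that $\vt=N+\frac n{p+1}$ satisfies \eqref{hyp}. Put $i=\lfloor\frac n{p+1}\rfloor$ and $R=\prod_{l=0}^i\frac{N+l}{N+h-l}$. If $0<v(a_p)<\frac h2$ and
$$i+v(R)-v(N)<v(a_p)<i+1+v(R)+v(N+h),$$
then $\bar V_{k,a_p}$ is an unramified twist of $\ind(\omega_2^n)$.
\end{cor}

\begin{remark}\label{remarks}
We comment on the scope of these results.
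\begin{itemize}
\item Let $r=k-2\equiv b \bmod (p-1)$ with $3\le b\le p-1$. Subject to \eqref{hyp}, Corollary~\ref{Qp} gives $\ind(\omega_2^{b+1})$ for $0<v(a_p)<1+v(r-b)$, and $\ind(\omega_2^{b+p})$ on the next open unit interval. This agrees with \cite[Thm.~1.1]{BG15}. The endpoints in the corollary resemble the slopes of the ghost series \cite{BP}, \cite{LTXZ}.
\item Take $p=11$, $f=3$, $h_j=15$, and the pattern $a_j=\frac1{24}$, $b_j=\frac{35}{24}$, $\epsilon_j=-1$. It satisfies \eqref{hyp}, and \eqref{cell} becomes $0\le s_{j-1}+s_j-s_{j+1}\le1$. By part (ii), \emph{every} rational slope in $(0,2)$ occurs with reducible reduction in parallel weight $16$. So the irreducibility statement in \cite{BG15} does not extend verbatim to other fields.
\item Condition \eqref{hyp} excludes a set of values of $\vt_j$ of upper density at most $8p/(p-1)^2$. It forces $p\ge11$. Theorem~\ref{main} needs no such hypothesis.
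\item We do not determine $n$ on every chamber, and Corollary~\ref{Qp} does not recover every case of \cite{BG15}. Our constant $C$ depends on the weights and is not made explicit. In particular, we do not prove the integrality conjecture for $\Q_p$.
\end{itemize}
\end{remark}

The method of \cite{BG15} rests on the $p$-adic Local Langlands Correspondence, which is not available in our generality. We use instead Kisin's vector bundle on the open unit disc \cite{Kis}. In \S\ref{criterion} we show that $\bar V$ can be read off from bases of this bundle on a sequence of annuli, provided that they nearly agree where the annuli meet. This is a variant of an approximation argument of Kedlaya \cite{Ked}. Related descent results were used to compute reductions in \cite{CL} and \cite{BL}.

Theorem~\ref{main} then takes two steps. In \S\ref{structure} we show that the locus where the reduction has a given induced shape is described by comparing the valuations of finitely many polynomials. For $K=\Q_p$ and $d=2$, a more precise result of this kind is due to Rozensztajn \cite{Roz}, by a method special to that case. In \S\ref{generic} we find in each chamber one point at which the ramification of the coefficient field forces the reduction to be induced.

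For Theorem~\ref{explicit} we write down the bases. Their entries are the classical Pad\'e approximants to a power of the variable. We estimate their coefficients in \S\ref{comb} and conclude in \S\ref{final}.

\section{Basics}

Throughout, $E$ is a finite extension of $K^{\mathrm{gal}}$ which we enlarge when necessary. Its ring of integers is $\cO$, with uniformizer $\varpi$ and residue field $\F$.

\subsection{Series and \'etale $\phi$-modules}\label{etale}

Let $\phi$ be the $E$-linear substitution $u\mapsto u^q$. If $g=\sum c_nu^n$ converges on the circle $v(u)=s$, put $v_s(g)=\min_n(v(c_n)+ns)$. For a matrix, take the minimum over its entries. Then $v_{s/q}(\phi g)=v_s(g)$.

Let $\fS=\cO[[u]]$, let $\cO_\cE$ be the $p$-adic completion of $\fS[1/u]$, and let $\cE=\cO_\cE[1/p]$. Let $\cO^\dagger\subset\cO_\cE$ consist of the series which converge on $0<v(u)\le t$ for some $t>0$. Since $v_s(g)$ is concave in $s$, each $g\in\cO^\dagger$ satisfies $v_s(g)\ge-cs$ for some $c$ and all small $s$.

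Let $G_\infty\subset G_K$ be the subgroup fixing a compatible system of $p$-power roots of $\pi$. It is the absolute Galois group of $\F_q((u))$. By \cite{Fon}, a matrix $B\in\GL_d(\cO_\cE)$ defines a representation of $G_\infty$ over $\cO$, on the solutions of $\phi(z)=Bz$. Two such matrices related by $B'=\phi(Z)BZ^{-1}$, with $Z\in\GL_d(\cE)$, define lattices in the same representation over $E$.

The groups $G_\infty$ and $G_K$ have the same tame quotient, and hence the same semisimple mod $p$ representations. So $\bar B\in\GL_d(\F((u)))$ defines a semisimple representation $\rho(\bar B)$ of $G_K$. The equation
\begin{equation}\label{simple}
\phi^m(z)=\lambda u^nz
\end{equation}
gives an unramified twist of $\ind(\omega_{fm}^n)$. After enlarging $\F$, every simple \'etale $\phi$-module has this form, with $n/(q^m-1)$ of exact period $m$ under multiplication by $q$ on $\Q/\Z$.

\subsection{Kisin's theorem}

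Regard the elements of $D$ as row vectors. A \emph{node} of type $(\sigma,j)$, for $j\ge0$, is a root of $u^{p^{i(\sigma)}q^j}=\sigma(\pi)$. Nodes of different types are distinct. At such a node $\xi$, let $\Lambda_\xi$ be the lattice of column vectors $y\in\bar\Q_p[[u-\xi]]^d$ such that
$$\ell\alpha^jy\equiv0\bmod(u-\xi)^l\quad\text{for all $l\ge0$ and all }\ell\in\mathrm{Fil}^l_\sigma.$$
At any other point let $\Lambda_\xi=\bar\Q_p[[u-\xi]]^d$.

A \emph{frame} on a disc or annulus is a $d\times d$ matrix of analytic functions over $E$ whose columns generate $\Lambda_\xi$ at every point $\xi$. Equivalently, the columns lie in each $\Lambda_\xi$, and the determinant vanishes to order $w_\sigma$ at the nodes of type $(\sigma,j)$ and nowhere else. Two frames differ by an invertible analytic matrix. If $X$ is a frame on an annulus contained in $v(u)\le1$, then $\alpha^{-1}\phi(X)$ is a frame on its preimage under $u\mapsto u^q$. Put
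$$\delta=\prod_\sigma\big(u^{p^{i(\sigma)}}-\sigma(\pi)\big)^{w_\sigma},\qquad w=\deg\delta.$$

\begin{theorem}[Kisin]\label{kisin}
If $(\alpha,x)$ is admissible, then there are a frame $Y$ on the open unit disc and a matrix $A\in\M_d(\fS)$ such that
$$\alpha Y=\phi(Y)A,\qquad \det A\in\delta\,\fS^\times,$$
and such that $A$ defines a lattice in $V_{\alpha,x}|_{G_\infty}$.
\end{theorem}

This is \cite[\S1.2, 1.3.8, 1.3.13, 2.1.5, 2.1.15]{Kis} in matrix form. Take the $\tau$-component of the Kisin module of a stable $\cO$-lattice. A basis of it is a basis of Kisin's bundle, whose completion at $\xi$ is by construction dual to $\Lambda_\xi$. Then $Y$ is the dual basis, and $A$ is the transpose of the matrix of $\varphi^f$.

We write $A_n=\phi^{n-1}(A)\cdots\phi(A)A$, so that $\alpha^nY=\phi^n(Y)A_n$. Note that $v_s(A^{-1})\ge-ws$ for all $s>0$.

\subsection{Cyclic vectors}

We view the $\phi$-module of $B$ as the space of row vectors with the operator $y\mapsto\phi(y)B$. A vector $y$ is \emph{cyclic} if $y$ and its first $d-1$ iterates form a basis. It is then killed by a unique operator $L=\phi^d+b_{d-1}\phi^{d-1}+\dots+b_0$.

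\begin{lemma}\label{cyclic}
Let $B$ be an invertible matrix over $\cE$ or over $\bar\F_p((u))$.
\begin{enumerate}
\item[(i)] There is a cyclic vector whose entries are polynomials of degree $<d$, with coefficients in any prescribed infinite subfield of $E$ or $\bar\F_p$.
\item[(ii)] Over $\cE$, if the module has an \'etale lattice, then for every cyclic vector the $b_i$ lie in $\cO_\cE$ and $b_0$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The determinant of the iterates is a non-zero multilinear function of $y(u),y(u^q),\dots,y(u^{q^{d-1}})$. These vectors are obtained from the coefficients of $y$ by an invertible Vandermonde matrix. So the determinant is a non-zero polynomial in those coefficients.

(ii) The iterates of $y$ are bounded, so they span a stable lattice. It is \'etale, because the determinant of the operator has the same valuation in every basis. Its reduction is spanned by the iterates of $y$, hence by $y$ and the first $d-1$ of them. Now apply Nakayama's lemma.
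\end{proof}

The next lemma uses the standard theory of Newton polygons of twisted polynomials (cf.\ \cite{LeB}). For $L=\sum b_i\phi^i$ over $\F((u))$ and $\nu\in\Q$, put $\pi_L(\nu)=\min_i(\mathrm{ord}_u\,b_i+q^i\nu)$. Let $R_{L,\nu}(T)=\sum\gamma_iT^i$, where $i$ runs over the indices attaining the minimum and $\gamma_i$ is the first non-zero coefficient of $b_i$. Call $\nu$ a \emph{break} if $R_{L,\nu}$ is not a monomial.

\begin{lemma}\label{newton}
\begin{enumerate}
\item[(i)] If the operator of a cyclic vector has two breaks, then $\rho(\bar B)$ is reducible.
\item[(ii)] Fix $n$ and $N$. Among the matrices $\bar B$ over $\bar\F_p[u]$ of degree $\le N$ and non-zero determinant, those for which $\rho(\bar B)$ is an unramified twist of $\ind(\omega_{fd}^n)$ form a constructible set defined over $\F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing lowest terms gives
$$\pi_{LL'}=\pi_L\circ\pi_{L'},\qquad R_{LL',\nu}=R_{L,\pi_{L'}(\nu)}R_{L',\nu}.$$
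Call $\nu$ and $\nu'$ equivalent if $\nu'-q^i\nu\in\Z[1/p]$ for some $i$. Each $\pi_L$ permutes every equivalence class $\mathfrak c$. Hence $R_{L,\mathfrak c}=\prod_{\nu\in\mathfrak c}R_{L,\nu}$, taken modulo monomials, is multiplicative in $L$.

Suppose that the module of $L$ is the simple module \eqref{simple}, and let $\kappa^m=\lambda$. Sending $z$ to $u^{n/(q^m-1)}$ embeds it in the field of Puiseux series equipped with the operator $\kappa\phi$. The order $\nu$ of the image of the cyclic vector is equivalent to $n/(q^m-1)$, and $R_{L,\nu}(\kappa)=0$. If $T^i$ and $T^j$ both occur in $R_{L,\nu}$, then $(q^j-q^i)\nu\in\Z$, so $m\mid j-i$. Thus $\nu$ is the only break, and $R_{L,\nu}$ is proportional to $T^m-\lambda$. This proves (i).

In general, a composition series of the module gives a factorization of $L$. So $\rho(\bar B)$ and the family $(R_{L,\mathfrak c})_{\mathfrak c}$ determine each other. The condition in (ii) therefore says that all the breaks are equivalent to $n/(q^d-1)$, and that the corresponding $R_{L,\mathfrak c}$ has the form $T^d-\lambda$. Choose $y$ as in Lemma~\ref{cyclic}. After clearing denominators, the $b_i$ are minors of bounded degree in $u$, whose coefficients are polynomials in those of $\bar B$ and $y$. The condition is thus constructible in $(\bar B,y)$, and we project to $\bar B$.
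\end{proof}

\section{Reductions from frames}\label{criterion}

\begin{prop}\label{crit}
Let $(\alpha,x)$ be admissible and let $B\in\GL_d(\cO^\dagger)$. Let $t_0>t_1>\cdots$ be positive rational numbers, none a power of $p$, with $t_{n+r}=t_n/q$ for a fixed $r\ge1$. Let $X_n$ be a frame on the annulus $I_n=\{t_{n+1}\le v(u)\le t_n\}$. Suppose that there is $\eta>0$ such that, for all large $n$,
$$X_{n+r}=\alpha^{-1}\phi(X_n)B\qquad\text{and}\qquad v_{t_{n+1}}(X_n^{-1}X_{n+1}-1)\ge\eta.$$
Then $\bar V_{\alpha,x}\cong\rho(\bar B)$.
\end{prop}

\begin{proof}
We may assume that the hypotheses hold for all $n$. Say that a matrix $g$ is \emph{close to $1$} on an annulus if $v_s(g-1)\ge\eta$ at all of its radii. Such matrices form a group.

We first construct frames $X^{(m)}$ on $I_0\cup\dots\cup I_m$ such that $X_n^{-1}X^{(m)}$ is close to $1$ on $I_n$ for $n\le m$. Take $X^{(0)}=X_0$. On the circle $v(u)=t_{m+1}$ the matrix $(X^{(m)})^{-1}X_{m+1}$ is close to $1$. By repeatedly splitting the error into non-negative and negative powers of $u$, we factor it as $g_+g_-^{-1}$. Here $g_+$ is analytic and close to $1$ on $v(u)\ge t_{m+1}$, and $g_-$ is so on $v(u)\le t_{m+1}$. Then $X^{(m)}g_+$ and $X_{m+1}g_-$ glue to give $X^{(m+1)}$.

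The $X^{(m)}$ are uniformly bounded on each $I_n$. As $E$ is locally compact, a subsequence converges coefficientwise. The bounds on $I_{n-1}$ and $I_{n+1}$ make the convergence uniform on $I_n$ for $n\ge1$. The limit $X$ is a frame on $0<v(u)\le t_1$, and $g_n=X_n^{-1}X$ is close to $1$ on $I_n$.

Put $B'=\phi(X)^{-1}\alpha X$. On $I_{n+r}$ it equals $\phi(g_n)^{-1}Bg_{n+r}$. So $v_s(B'^{\pm1}-B^{\pm1})\ge\eta-cs$ for some $c$ and all small $s$. Letting $s\to0$, we find that $B'\in\GL_d(\cO^\dagger)$ and $\bar B'=\bar B$.

Finally, $Z=X^{-1}Y$ is invertible and analytic on $0<v(u)\le t_1$, and it satisfies $Z=B'^{-1}\phi(Z)A$. Hence $v_{s/q}(Z^{\pm1})\ge v_s(Z^{\pm1})-c's$ for small $s$. Summing a geometric series shows that $v_{s/q^n}(Z^{\pm1})$ is bounded below, so $Z^{\pm1}$ has bounded coefficients. Thus $Z\in\GL_d(\cE)$, and $A$ and $B'$ define lattices in the same representation. The Brauer--Nesbitt theorem finishes the proof.
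\end{proof}

\section{Structure of the sets $\cS_n$}\label{structure}

Fix $K$, $d$ and the weights. Represent each flag by an invertible matrix whose first rows span its steps. Let $\cS$ be the set of admissible pairs $(\alpha,x)$ over $\bar\Q_p$. For $n$ modulo $q^d-1$, let $\cS_n\subset\cS$ be the subset on which $\bar V_{\alpha,x}$ is an unramified twist of $\ind(\omega_{fd}^n)$.

Fix a rational number $0<t<1/q$ which is not a power of $p$. A \emph{certificate} for $(\alpha,x)$ is a pair $X\in\M_d(\bar\Q_p[u])$, $B\in\M_d(\bar\Z_p[u])$ such that:
\begin{enumerate}
\item[(a)] $X$ is a frame on $t/q\le v(u)\le t$;
\item[(b)] $v_t(\det B-cu^w)>wt$ for some $c\in\bar\Z_p^\times$;
\item[(c)] $v_{t/q}(X^{-1}\alpha^{-1}\phi(X)B-1)>wt$.
\end{enumerate}
The point of the next lemma is that its bound does not involve the coefficient field.

\begin{lemma}\label{cert}
\begin{enumerate}
\item[(i)] If $(X,B)$ is a certificate for $(\alpha,x)\in\cS$, then $\bar V_{\alpha,x}\cong\rho(\bar B)$.
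\item[(ii)] There is an $N$ such that every point of $\cS$ has a certificate of degree $\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (b), $B$ is invertible on $0<v(u)\le t$, lies in $\GL_d(\cO^\dagger)$, and has $v_s(B^{-1})\ge-ws$ for $s\le t$. Put
$$B_n=\phi^{n-1}(B)\cdots B,\qquad X_n=\alpha^{-n}\phi^n(X)B_n,\qquad t_n=t/q^n.$$
Then $X_n$ is a frame on $I_n$, we have $X_{n+1}=\alpha^{-1}\phi(X_n)B$, and
$$X_n^{-1}X_{n+1}-1=B_n^{-1}\phi^n\big(X^{-1}\alpha^{-1}\phi(X)B-1\big)B_n.$$
Since $v_{t_{n+1}}(B_n)\ge0$ and $v_{t_{n+1}}(B_n^{-1})\ge-wt$, Proposition~\ref{crit} applies by (c).

(ii) We truncate $Y$ and $A$. The matrix $y=Y(0)^{-1}Y$ satisfies $y=A(0)^{-1}\phi(y)A$ and $y(0)=1$. So it is the $u$-adic limit of $A(0)^{-n}A_n$. Consecutive terms of this sequence differ by $A(0)^{-n-1}(\phi^n(A)-A(0))A_n$, and $v(\det A(0))\le w$. Therefore
$$v_s(y)\ge\min\Big(0,\ \min_{n\ge0}\big(q^ns-(n+1)w\big)\Big).$$
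Also $\det y$ equals $\prod_{n\ge0}\big(\phi^n(\delta)/\delta(0)\big)$ up to a unit of $\fS$. So for each fixed $s$, the numbers $v_s(y^{\pm1})$ are bounded below uniformly on $\cS$.

Let $h$ be the largest weight. Put $\Omega=u^m\prod_\xi(u-\xi)^h$, where $\xi$ runs over the nodes in the annulus in (a). Let $X$ be the remainder of $Y$ under Weierstrass division by $\Omega$ on the disc $v(u)\ge t'=t/(2q)$. The difference $Y(0)^{-1}X-y$ is divisible by $u^m$, and $v_{t'}$ of it is at least $v_{t'}(y)$.

Write $X=Y(1+\varepsilon)$. Since $\Omega$ cancels the poles of $Y^{-1}$, the matrix $\varepsilon$ is analytic on the annulus. On the two boundary circles, and hence throughout the annulus, $v_s(\varepsilon)\ge mt'-c_1$ with $c_1$ uniform on $\cS$. Let $B$ be the truncation of $A$ modulo $u^m$. Then $B=A(1+\varepsilon')$ with $v_s(\varepsilon')\ge(m-w)s$, and
$$X^{-1}\alpha^{-1}\phi(X)B=(1+\varepsilon)^{-1}\big(1+A^{-1}\phi(\varepsilon)A\big)(1+\varepsilon').$$
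All the roots of $\delta$ have valuation $>t$. So (a), (b) and (c) hold once $m$ exceeds a bound which is uniform on $\cS$.
\end{proof}

\begin{prop}\label{qe}
There are finitely many polynomials $F_k$ in the entries of $\alpha$ and $x$, with coefficients in $K^{\mathrm{gal}}$, such that membership of $(\alpha,x)$ in $\cS$ and in each $\cS_n$ depends only on the set of pairs $(k,l)$ with $v(F_k(\alpha,x))\le v(F_l(\alpha,x))$.
\end{prop}

\begin{proof}
We use Robinson's theorem \cite[Thm.~2.1.1]{HHM}. Over an algebraically closed non-trivially valued field, every first order formula in the ring operations and the relation $v(a)\le v(b)$ is equivalent to one without quantifiers, in the same parameters. It therefore suffices to define our sets by such formulas, with parameters in $K^{\mathrm{gal}}$. (Equations are covered by including $0$ among the $F_k$.)

Weak admissibility is a first order condition, since it compares valuations of determinants with dimensions of intersections, over all $\alpha$-stable subspaces. For matrices of degree $\le N$, conditions (a), (b) and (c) are first order. Indeed, they involve only divisibility by fixed polynomials over $K^{\mathrm{gal}}$, the absence of further zeros in a fixed annulus, and valuations of finitely many coefficients. By Lemma~\ref{cert}, a point of $\cS$ lies in $\cS_n$ if and only if it has a certificate of degree $\le N$ with $\bar B$ in the constructible set of Lemma~\ref{newton}(ii). This too is first order.
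\end{proof}

\section{Non-exceptional slopes}\label{generic}

We first exhibit some points at which the reduction has to be induced.

\begin{prop}\label{special}
Let $(\alpha,x)\in\cS$. Suppose that $x$ and the ratios $\alpha_i/\alpha_1$ are defined over a finite extension $E'$ of $K^{\mathrm{gal}}$, and that $v(\alpha_1)$ has order $d$ in $\Q/v(E'^\times)$. Then $(\alpha,x)\in\cS_n$ for some $n$.
\end{prop}

\begin{proof}
Write $Y=\sum_k\beta_kY_k$, where $(\beta_k)$ is a basis of $E/E'$ and the $Y_k$ have coefficients in $E'$. The conditions at the nodes of a given type say that certain $E'$-linear forms are divisible by certain polynomials over $E'$. So the columns of each $Y_k$ satisfy them, and $T_k=Y^{-1}Y_k$ is analytic on the open disc.

Let $s=t/q^n$. From $\alpha^nY=\phi^n(Y)A_n$ we see that $v_s((\alpha^nY)^{\pm1})$ is bounded below independently of $n$. As $\alpha$ is diagonal, the same is true of $v_s(\alpha^nY_k)$, and hence of $v_s(T_k)$. Thus $T_k\in\M_d(\fS[1/p])$.

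Choose $d$ linearly independent columns from among those of the $Y_k$. They form a matrix $Y'=YT$ with coefficients in $E'$, where $T\in\M_d(\fS[1/p])$ and $\det T\neq0$. Then
$$\phi(T)^{-1}AT=\phi(Y')^{-1}\alpha Y'=\alpha_1A',$$
where the entries of $A'$ lie in $E'((u))\cap\mathrm{Frac}\,\fS=\mathrm{Frac}\,\cO_{E'}[[u]]$.

Choose a cyclic vector for $\alpha_1A'$ with entries in $E'[u]$. The coefficients of its operator satisfy $b_i\in\alpha_1^{d-i}\,\mathrm{Frac}\,\cO_{E'}[[u]]$. By the hypothesis on $v(\alpha_1)$, no $b_i$ with $0<i<d$ is a unit of $\cO_\cE$. By Lemma~\ref{cyclic}(ii), the operator therefore reduces to $\phi^d+\bar b_0$ with $\bar b_0\ne0$. Multiplying the cyclic vector by a suitable element of $1+u\F[[u]]$ brings this to the form \eqref{simple} with $m=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An unramified twist multiplies $\alpha$ by a unit, and changes neither the slopes nor membership in $\cS_n$. So we may assume that $\det\alpha=c_0:=\prod_\sigma\sigma(\pi)^{w_\sigma}$.

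Substitute $x$ and $\alpha_d=c_0/(\alpha_1\cdots\alpha_{d-1})$ in the polynomials of Proposition~\ref{qe}. We obtain Laurent polynomials in $\alpha_1,\dots,\alpha_{d-1}$ over $E_0$, whose number and degrees are bounded independently of $x$. Consider all their non-zero terms. For any two terms with different exponents, take the hyperplane on which their valuations agree. These hyperplanes have the required form, and their number is bounded.

On a chamber of the complement, each non-zero polynomial has a single term of least valuation, and all comparisons between terms are constant. So membership in $\cS$ and in each $\cS_n$ depends only on the chamber.

It remains to find, in a chamber contained in $\cS$, one point lying in some $\cS_n$. Take a finite extension $E'/E_0$ with value group $\frac1M\Z$, where $M$ is large. Choose $\gamma_2,\dots,\gamma_d\in E'^\times$, let $\alpha_1$ be a $d$-th root of $c_0/(\gamma_2\cdots\gamma_d)$, and put $\alpha_i=\gamma_i\alpha_1$. By changing $v(\gamma_2)$ by at most $d/M$ we can arrange that $Mv(\alpha_1^d)\equiv1\bmod d$. Then $v(\alpha_1)$ has order $d$ modulo $\frac1M\Z$. As the chamber is open, for large $M$ it contains the slopes of such a point. Proposition~\ref{special} applies to this point.
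\end{proof}

\begin{proof}[Proof of Corollary~\ref{irred}]
Since $\det\bar A\in u^w\F[[u]]^\times$, the determinant of $\bar V_{\alpha,x}$ on inertia is $\omega_f^w$. So for non-exceptional slopes $n\equiv w\bmod(q-1)$. As $p$ is odd, $w\equiv\sum_\sigma(k_\sigma-1)\bmod2$, and hence $n$ is odd. Thus $q+1\nmid n$, and $\ind(\omega_{2f}^n)$ is irreducible.
\end{proof}

\section{Combinatorial lemmas}\label{comb}

From now on we are in the setting of Theorem~\ref{explicit}. In this section we fix $j$ and drop it from the notation. Condition \eqref{hyp} implies that $\{\vt\}$ and $1-\{\vt\}$ exceed $4/(p-1)$, so $p\ge11$. We use fractional powers of $u$ for bookkeeping, and fix compatible fractional powers of $p$.

The set $[a,a']\cup[b,b']$ contains exactly $h+1$ points of $a+\Z$ and exactly $h+1$ points of $b+\Z$. For such a point $\nu$ put $c(\nu)=p^{-\nu}/\Pi(\nu)$. Define
$$T=\begin{pmatrix}\sum\limits_{\nu\in[a,a']\cap(a+\Z)}c(\nu)u^\nu&\sum\limits_{\nu\in[a,a']\cap(b+\Z)}c(\nu)u^\nu\\[3mm] \sum\limits_{\nu\in[b,b']\cap(a+\Z)}c(\nu)u^\nu&\sum\limits_{\nu\in[b,b']\cap(b+\Z)}c(\nu)u^\nu\end{pmatrix}.$$

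\begin{lemma}\label{pade}
The sum of the rows of $T$ is divisible by $(u-p)^h$, and $\det T=c(a)c(b)u^{a+b}(1-u/p)^h$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, $\sum_\nu g(\nu)/\Pi(\nu)=0$ for every polynomial $g$ of degree $<h$, where the sum is over the $h+1$ points of either class. This gives the first claim. Moreover, $u^{-a-b}\det T$ is a polynomial of degree $\le h$ with constant term $c(a)c(b)$. It is divisible by $(u-p)^h$ by the first claim.
\end{proof}

Put $U=\diag(u^a,u^b)$ and $R=\diag(c(a),c(b))$, and define $U',R'$ in the same way from $a',b'$. Let $W$ be the permutation matrix of sign $\epsilon$. Define $P$ and $Q$ by
\begin{equation}\label{fact}
T=RUP=R'U'WQ.
\end{equation}
Then $P-1$ involves only positive powers of $u$, and $Q-1$ only negative powers. By Lemma~\ref{pade},
\begin{equation}\label{dets}
\det Q=(1-p/u)^h,\qquad v(\det R')=v(\det R)-h.
\end{equation}
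For $y,z>0$ put
$$e_y(z)=2v(\lfloor z\rfloor!)+\max\{v(k):k\ge1,\ |k-y|\le z\},$$
where the maximum of the empty set is $0$. Write $\vt'=b'-a'$.

\begin{lemma}\label{coeff}
Let $z>0$. Put $m=m^a$ for the first row and $m=m^b$ for the second. In each row,
\begin{enumerate}
\item[(i)] the coefficients of $u^z$ in $P$ have valuation $\ge-z+v(m)-e_\vt(z)$;
\item[(ii)] the coefficients of $u^{-z}$ in $Q$ have valuation $\ge z+v(m)-e_{\vt'}(z)$.
\end{enumerate}
If $m\neq0$, then the off-diagonal entry of that row of $Q$ has exactly one term with $z<1$. For this term (ii) is an equality if $e_{\vt'}(z)=0$.
\end{lemma}

\begin{proof}
If $m=0$, then the relevant interval is a point and there are no such terms. So let $m\ne0$. Let $G$ be the non-decreasing function on $\R$ with $G(0)=0$ and $G(y')-G(y)=\sum v(k)$ for $y<y'$, the sum being over the non-zero integers $k\in(y,y']$. For the points $\nu$ above,
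$$v(\Pi(\nu))=G(\nu-a)+G(\nu-b)+G(a'-\nu)+G(b'-\nu).$$

A coefficient in (i) has the form $c(\nu_0+z)/c(\nu_0)$, with $\nu_0\in\{a,b\}$. As $\nu$ moves from $\nu_0$ to $\nu_0+z$, the last two terms do not increase. One of them starts at $G(m)$, and so it drops by at least $v(m)$. One of the first two terms increases by $v(\lfloor z\rfloor!)$. The other increases by $\sum v(k)$, where $k$ runs over at most $\lfloor z\rfloor+1$ consecutive positive integers within distance $z$ of $\vt$. This sum is at most $v(\lfloor z\rfloor!)+\max v(k)$, which proves (i).

A coefficient in (ii) has the form $c(\nu_0-z)/c(\nu_0)$, with $\nu_0\in\{a',b'\}$. Here $\nu_0=a+m^a$ in the first row and $\nu_0=b+m^b$ in the second. The same argument applies, with the two pairs of terms interchanged and $\vt'$ in place of $\vt$.

Finally, the first point below $\nu_0$ in the other class lies in the same interval as $\nu_0$. Indeed, that interval either has positive integral length or begins in the other class. At this point $G(\nu-a)+G(\nu-b)$ has dropped by exactly $v(m)$. This gives the last assertion.
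\end{proof}

Let $Z=\diag(z_1,z_2)$ be a constant matrix with $v(z_1/z_2)=\zeta$. Put $P^*=Z^{-1}PZ$ and $Q^*=Z^{-1}QZ$. From now on, let $t=\frac{p-1}2$.

\begin{lemma}\label{estimates}
Assume \eqref{hyp} and \eqref{cell}. Then:
\begin{enumerate}
\item[(i)] $v_t(P^*-1)>1$.
\item[(ii)] $Q^*$ has integral coefficients, and $v_s((Q^*)^{\pm1})\ge-s$ for $0<s\le\frac12$.
\item[(iii)] If both inequalities for $\zeta$ are strict, then $\bar Q^*=1$. If one is an equality, then $\bar Q^*-1$ consists of a single non-zero off-diagonal monomial, with negative exponent.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by $Z$ subtracts $\zeta$ from the valuations in the $(1,2)$ entry and adds $\zeta$ to those in the $(2,1)$ entry. By \eqref{cell},
$$v(m^a)-\zeta\ge-(1-\{\vt\}),\qquad v(m^b)+\zeta\ge-\{\vt\}.$$
In these two entries of $P$ we have $\{z\}=\{\vt\}$ and $\{z\}=1-\{\vt\}$ respectively. In $Q$ the two values are interchanged. On the diagonal $z$ is an integer. So by Lemma~\ref{coeff}, the coefficients of $u^z$ in $P^*$ and of $u^{-z}$ in $Q^*$ have valuation at least
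$$-\lceil z\rceil-e_\vt(z)\qquad\text{and}\qquad\lfloor z\rfloor-e_{\vt'}(z)$$
respectively. Note that $2v(\lfloor z\rfloor!)\le z/5$, and that this quantity vanishes for $z\le10$.

(i) Every $z$ which occurs satisfies $(p-1)z/4>1$. By \eqref{hyp}, the maximum in $e_\vt(z)$ is less than $(p-1)z/4-1$. Therefore
$$tz-\lceil z\rceil-e_\vt(z)>\tfrac{p-1}4z+1-\lceil z\rceil-2v(\lfloor z\rfloor!).$$
For $z\le1$ the right side is $(p-1)z/4>1$. For $z>1$ it is at least $(\frac52-1-\frac15)z>1$.

(ii) Recall that $\vt'=p\vt_{j+1}$. If $k\geq 1$ is a multiple of $p$ with $|k-\vt'|\le z$, then \eqref{hyp} applied to $k/p$ gives $v(k)<z/4$. Hence $e_{\vt'}(z)$ is $0$ for $z\le4$, is at most $z/4$ for $z\le10$, and is always at most $z/4+z/5$. It follows that $e_{\vt'}(z)\le(z-1)/2$ for all $z\ge1$.

So the terms of $Q^*$ with $z<1$ are integral, and those with $z\ge1$ have coefficients of valuation $>(z-1)/2\geq 0$. This gives $v_s(Q^*)\ge-s$ for $s\le\frac12$. The same bound holds for the inverse, because $v_s(\det Q^*)=0$ by \eqref{dets}.

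(iii) We have just seen that the terms with $z\ge1$ vanish mod $\varpi$. By the last part of Lemma~\ref{coeff}, the two remaining coefficients have valuations $1-\{\vt\}+v(m^a)-\zeta$ and $\{\vt\}+v(m^b)+\zeta$.
\end{proof}

\section{Irreducible and reducible cases over unramified fields}\label{final}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $\phi_p$ be the substitution $u\mapsto u^p$, so that $\phi=\phi_p^f$. Extend all the data periodically to $j\ge0$. Put $L_j=\diag(\lambda_0\cdots\lambda_{j-1},\mu_0\cdots\mu_{j-1})$, so that $L_{j+f}=L_j\alpha$. The nodes are the roots of the polynomials $u^{p^j}-p$, and the conditions there read
$$(1,1)L_jy\equiv0\bmod(u^{p^j}-p)^{h_j}.$$

Choose the matrices $Z_j$ periodic, with $v(\det R_jZ_j)=0$. Put
$$F_j=L_j^{-1}T_jZ_j,\qquad H_j=L_j^{-1}R_jZ_jU_j.$$
Then $F_{j+f}=\alpha^{-1}F_j$, and \eqref{fact} gives
\begin{equation}\label{two}
F_j=H_jP_j^*=\phi_p(H_{j+1})\,B_j,\qquad B_j=C_jQ_j^*,
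\end{equation}
where
$$C_j=Z_{j+1}^{-1}R_{j+1}^{-1}\diag(\lambda_j,\mu_j)R'_jW_jZ_j.$$

The matrix $C_j$ has two non-zero entries. Their product is a unit, by \eqref{dets}. The valuation of their ratio is
$$\epsilon_j\zeta_j-\zeta_{j+1}+2s_j-h_j+v\left(\frac{c_{j+1}(b_{j+1})\,c_j(a'_j)}{c_{j+1}(a_{j+1})\,c_j(b'_j)}\right),$$
which is zero by \eqref{zeta}. So both entries are units.

Now put $B_{[j]}=\phi_p^{j-1}(B_{j-1})\cdots\phi_p(B_1)B_0$, and
$$X_j=\phi_p^j(F_j)B_{[j]}U_0^{-1},\qquad B=\phi(U_0)B_{[f]}U_0^{-1}.$$
We check the hypotheses of Proposition~\ref{crit}, with $t_j=t/p^j$ and $r=f$.

The matrix $F_jU_j^{-1}$ involves only integral powers of $u$. By \eqref{two}, so does $\phi_p(U_{j+1})B_jU_j^{-1}$. Hence $X_j$ and $B$ are matrices of Laurent polynomials. We have $B\in\GL_2(\cO^\dagger)$ by Lemma~\ref{estimates}(ii) and \eqref{dets}. By construction, $X_{j+f}=\alpha^{-1}\phi(X_j)B$.

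Since $1<t<p$, the nodes in $I_j$ are exactly the roots of $u^{p^j}-p$. By \eqref{dets}, $\det B_{[j]}$ has no zeros on $I_j$. So Lemma~\ref{pade} shows that $X_j$ is a frame on $I_j$.

By \eqref{two},
$$X_{j-1}^{-1}X_j-1=U_0B_{[j]}^{-1}\,\phi_p^j(P_j^*-1)\,B_{[j]}U_0^{-1}.$$
Lemma~\ref{estimates}(ii) gives
$$v_{t_j}(B_{[j]}^{\pm1})\ge-t_j(1+p+\dots+p^{j-1})>-\tfrac12.$$
Therefore
$$v_{t_j}(X_{j-1}^{-1}X_j-1)\ge v_t(P^*_j-1)-1-\vt_0t_j.$$
By Lemma~\ref{estimates}(i) and periodicity, this exceeds a positive constant for large $j$. Hence $\bar V\cong\rho(\bar B)$.

It remains to identify $\rho(\bar B)$. The substitution $y=U_0y'$ turns $\phi(y)=\bar By$ into $\phi(y')=\bar B_{[f]}y'$.

(i) By Lemma~\ref{estimates}(iii), and since $\prod\epsilon_j=-1$, the matrix $\bar B_{[f]}$ is constant and antidiagonal. So $\phi^2(y_1)=cu^{(q^2-1)a_0}y_1$ for some $c\in\F^\times$. This is \eqref{simple} with $m=2$. The representation is irreducible, because $qa_0\equiv b_0\not\equiv a_0\bmod\Z$.

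(ii) Now $\bar B_{[f]}$ has non-zero constant antidiagonal entries and exactly one non-zero diagonal entry, of the form $cu^{-z}$ with $z>0$. The corresponding coordinate $y'_i$ is cyclic and satisfies
$$\phi^2(y_i')=cu^{-qz}\phi(y'_i)+c'y'_i,\qquad c,c'\in\F^\times.$$
This equation has the two breaks $-z/(q-1)$ and $qz/(q-1)$. Passing from $y'_i$ to $y_i$ translates both by the same amount. So $\bar V$ is reducible, by Lemma~\ref{newton}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Qp}]
Here $f=1$, and we may take $s_0=v(a_p)$. Use the pattern $a=n/(p^2-1)$, $b=pa+N$, $\epsilon=-1$. It has $m^a=N+h$, $m^b=-N$ and $a'-a=i+\{\vt\}$. Up to sign,
\begin{align*}
\Pi(a)&=i!\prod_{l=i+1}^{h}(N+l),&\Pi(b')&=(h-i-1)!\prod_{l=h-i}^h(N+l),\\
\Pi(a')&=i!\prod_{l=0}^{h-i-1}(N+l),&\Pi(b)&=(h-i-1)!\prod_{l=0}^{i}(N+l).
\end{align*}
So $\Pi(a')\Pi(b)/(\Pi(b')\Pi(a))=\pm R^2$, with $R$ as in the corollary. Equation \eqref{zeta} becomes $\zeta=v(a_p)-i-\{\vt\}-v(R)$. The stated inequalities are thus the strict form of \eqref{cell}, and Theorem~\ref{explicit}(i) applies.
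\end{proof}

\end{document}
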